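\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\tg}{\tilde g}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pd}{\mathfrak d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1: #2}}

\title{A stability dichotomy for local energy decay about stationary black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the wave equation near the trapped null geodesics of a stationary space-time, and ask when local energy decay survives small, time-dependent perturbations of the metric. For stationary, axisymmetric metrics in $3+1$ dimensions whose trapped geodesics have nonzero energy, there are only two possibilities. If the recurrent part of the trapped set is partially hyperbolic, the high frequency local energy estimate holds with a loss of $\eps$ derivatives on every nearby metric, with no symmetry or decay in time required of the perturbation. Otherwise, there are arbitrarily small, time-periodic perturbations for which no finite loss suffices and some smooth solution grows exponentially.

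The same dichotomy holds without symmetry in $2+1$ dimensions, and for trapping of zero entropy in $3+1$ dimensions. Partial hyperbolicity is necessary in every dimension. The trapped set may be fractal, and no pressure condition is imposed.
\end{abstract}

\section{Introduction}

In the exterior of the Schwarzschild black hole,
\[
ds^2=-(1-2M/r)dt^2+(1-2M/r)^{-1}dr^2+r^2d\omega^2 ,
\]
light can orbit forever on the photon sphere $r=3M$. Waves of high frequency follow these orbits for a long time, so an integrated local energy estimate must lose regularity \cite{Ral,Sb}. Blue and Soffer \cite{BS} showed that $\eps$ derivatives are enough, both here and on warped products with one unstable surface of closed geodesics. Their motivation was that a large loss obstructs nonlinear arguments, and ultimately the study of black hole stability. The loss was later reduced to a logarithm \cite{MMTT}, and local energy decay was extended to all subextremal Kerr solutions \cite{DRS}.

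Other stationary, axisymmetric black holes can trap light in far more complicated ways. Chaotic and stable photon orbits are found around black holes with hair and around pairs of black holes \cite{Cu,DS}. In a nonlinear problem, moreover, the metric is only close to a stationary one. Thus one wants to know which kinds of trapping give estimates that persist under time-dependent perturbation.

For stationary problems, there are several sufficient conditions for a small loss. The trapped set may be a normally hyperbolic, symplectic manifold \cite{WZ,NZ2}, as it is on the Kerr solution \cite{Dy}. It may be a hyperbolic set satisfying a pressure condition \cite{NZ1}. In two space dimensions, the pressure condition was removed for hyperbolic surfaces \cite{BD} and for convex obstacles \cite{Va} by the fractal uncertainty principle. Degenerate trapping costs a fixed fraction of a derivative \cite{CW}, and stable trapping allows only logarithmic decay \cite{Ke}. For time-dependent metrics, the closest results are those of Hintz \cite{Hi} and Ma and Szeftel \cite{MS}, which concern normally hyperbolic trapping and perturbations that decay in time. Particular time-periodic geometries with exponential growth were built in \cite{PR,CR}. Here we give a condition which is both necessary and sufficient.

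We consider a stationary metric $g$ on $\R\times\Sigma$, with $\dim\Sigma=n$, and a region $\Omega\subset\Sigma$. The trapped set $K$ consists of the null geodesics which never leave $\overline\Omega$. Let
\[
E_s[u](t)=\|u(t)\|_{H^{1+s}}^2+\|\partial_tu(t)\|_{H^s}^2 .
\]
A metric $\tg$ \emph{has local decay with loss $s$} if there is a constant $C$ such that
\begin{equation}\label{LE}
\int_0^{t_1}E_0[u]\,dt\le C\Big(E_s[u](0)+\int_0^{t_1}\big(\|\Box_{\tg}u\|_{H^s}^2+E_{-1}[u]\big)dt\Big)
\end{equation}
for all $t_1>0$ and all smooth $u$ supported in $[0,t_1]\times\overline\Omega$. This is the part of integrated local energy decay which is governed by trapping. The support condition removes the horizon and infinity from the problem. The last term removes bounded frequencies, whose behavior is a matter of mode stability.

The following are our results. The conditions and the dynamical terms are explained in section \ref{sSetup}. Neighborhoods of $g$ are taken in the $C^\infty$ topology, uniformly in time, and contain metrics with no symmetry which never settle down.

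\begin{theorem}\label{main}
Assume conditions 1--3 of section \ref{sSetup}, and one of the following:
\begin{itemize}
\item[(i)] $n=3$, and $g$ and $\Omega$ are axisymmetric;
\item[(ii)] $n=3$, and the flow on $K$ has zero topological entropy;
\item[(iii)] $n=2$.
\end{itemize}
Then exactly one of the following holds.
\begin{itemize}
\item[(I)] Every chain transitive subset of $K$ is partially hyperbolic. For every $\eps>0$, all metrics in some neighborhood of $g$ have local decay with loss $\eps$.
\item[(II)] Every neighborhood of $g$ contains a time-periodic metric $\tg$, equal to $g$ outside $\Omega$, for which \eqref{LE} fails for every $s$. Moreover, $\Box_{\tg}u=0$ has a solution with data in $C_c^\infty(\Omega)$ whose energy $E_\Omega$ in $\Omega$ satisfies $\limsup_{t\to\infty}t^{-1}\log E_\Omega(t)>0$.
\end{itemize}
\end{theorem}

In particular, if some finite loss is stable under perturbation, then an arbitrarily small loss is. The subextremal Kerr solutions fall under (I). A warped product with round fibers and a single neck falls under (I) if the neck is nondegenerate. If it is degenerate, it falls under (II), even when the stationary problem has a finite loss as in \cite{CW}.

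The theorem comes from two statements which hold in all dimensions.

\begin{theorem}\label{unstable}
Assume conditions 1--3. If some chain transitive subset of $K$ is not partially hyperbolic, then (II) holds.
\end{theorem}

\begin{theorem}\label{stable}
Assume conditions 1--3. If every chain transitive subset of $K$ is partially hyperbolic and thin, then (I) holds.
\end{theorem}

Thinness is automatic in cases (i)--(iii). We do not decide what happens for partially hyperbolic trapping which is not thin, so the dichotomy remains open for general metrics without symmetry in $3+1$ dimensions.

The form of theorem \ref{main} is modeled on Ma\~n\'e's characterization of structural stability \cite{Ma}. For theorem \ref{unstable}, we apply a theorem of Bochi and Viana \cite{BV} on a space of pseudo-orbits, and produce an attracting, blue-shifted light ray. Amplification along a periodic ray is also the mechanism in \cite{PR,CR}.

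For theorem \ref{stable}, we use a propagation observable which is monotone along the flow and is regularized at the scale of a wave packet. Such escape functions go back to Sj\"ostrand \cite{Sj}, and their use as weights on wave packets follows Faure and Tsujii \cite{FT}. As in \cite{NZ2}, we propagate for a time which is large but independent of the frequency. On this time scale the evolution of wave packets is linear, and the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD} gives strict decay where the observable gives none. Since only bounded times appear, the argument tolerates time dependence and needs no regularity of the invariant foliations.

Section \ref{sSetup} gives the conditions and reduces the equation to first order. Theorem \ref{unstable} is proven in section \ref{sGrowth}. Section \ref{sPackets} collects estimates for wave packets. The observable is introduced in section \ref{sHeis}, combined with the uncertainty principle in section \ref{sRefine}, and used in section \ref{sDecay} to prove theorem \ref{stable}. In section \ref{sAngular}, we verify thinness and conclude. The appendix contains a lemma on nearly trapped orbits.

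\section{Setup}\label{sSetup}

In this section, we describe the metrics and the flow, and replace the wave equation by a first order equation.

Let $\Sigma$ be a closed, connected manifold of dimension $n\ge2$. It serves only as a container: a bounded part of a stationary space-time with spacelike slices can be extended to such a manifold by doubling. All metrics have the form
\[
N^2\big(-dt^2+\gamma_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)\big),
\]
where $N>0$, $\gamma$ is Riemannian, and all derivatives of the coefficients are bounded. A \emph{neighborhood} of $g$ is the set of metrics whose coefficients are within $\delta$ of those of $g$ in $C^k(\R\times\Sigma)$, for some $k$ and some small $\delta$. Axisymmetry means invariance under a nontrivial circle action on $\Sigma$.

Future directed null geodesics, parametrized by $t$, are the trajectories of the Hamiltonian
\[
a=|\xi|_\gamma-\beta\cdot\xi .
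\]
The flow acts on $T^*\Sigma\setminus0$ and on $S^*\Sigma=(T^*\Sigma\setminus0)/\R_+$. For $g$, we denote it by $\varphi_t$ and set $\kappa=\varphi_1$. Let $K\subset S^*\Sigma$ be the set of points whose whole orbit lies over $\overline\Omega$. We assume the following.
\begin{enumerate}
\item The coefficients of $g$ are independent of $t$, the set $\Omega$ is open, and $\overline\Omega\ne\Sigma$.
\item The set $K$ lies over $\Omega$, so that no trapped geodesic touches $\partial\Omega$.
\item The conserved energy $a$ does not vanish on $K$.
\end{enumerate}
Ergoregions are allowed. On a subextremal Kerr solution, $\Omega$ can be any shell $r_1<r<r_2$ outside the horizon which contains the photon region.

We fix a smooth, positive function $|\zeta|$ on $T^*\Sigma\setminus0$ which is homogeneous of degree one and equals $|a|$ near $K$. Near $K$, the flow preserves the contact form $\alpha=|a|^{-1}\xi\cdot dx$ and has no fixed points. Hence $d\kappa$ acts symplectically on $\ker\alpha$.

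\begin{definition}
Let $\Lambda\subset\{a\neq0\}$ be nonempty, compact, and $\kappa$-invariant. It is \emph{chain transitive} if, for every $\eta>0$, any two of its points are joined by a finite sequence in $\Lambda$ with $\dist(\kappa\rho_j,\rho_{j+1})<\eta$. It is \emph{partially hyperbolic} if $\ker\alpha$ has a dominated splitting over $\Lambda$. This means a nontrivial, continuous, invariant splitting $E\oplus E'$ with $|d\kappa^je'|\le Ce^{-cj}|d\kappa^je|$ for all $j\geq0$ and all unit vectors $e\in E$, $e'\in E'$ at the same point.
\end{definition}

We recall some standard facts. A dominated splitting with $\dim E=d$ exists exactly when the ratio of the $(d+1)$st to the $d$th singular value of $d\kappa^j|_{\ker\alpha}$ decays exponentially, uniformly on $\Lambda$ \cite{BG}. It is then unique. In the symplectic case, it gives a splitting
\[
TS^*\Sigma|_\Lambda=E^u\oplus E^c\oplus E^s,\qquad \dim E^u=\dim E^s=d,\quad 1\le d\le n-1,
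\]
in which $E^u$ is expanded and dominates $E^c\oplus E^s$, and $E^s$ has the same properties for $\kappa^{-1}$ \cite[Theorem 2.2]{Bo}. We have put the flow direction in $E^c$. The bundles $E^u$ and $E^s$ are isotropic, dual to each other, and symplectically orthogonal to $E^c$. They are tangent to strong unstable and strong stable leaves, whose local pieces vary continuously \cite{HPS}.

\begin{definition}
A partially hyperbolic set $\Lambda$ is \emph{thin} if, for some such splitting, either
\begin{itemize}
\item[(a)] $d=1$, and $\Lambda$ contains no arc of a strong stable or strong unstable leaf; or
\item[(b)] no two distinct points of $\Lambda$ lie on the same strong stable or strong unstable leaf.
\end{itemize}
\end{definition}

If $\Lambda$ is thin and partially hyperbolic, so is the maximal invariant set in a small enough neighborhood of $\Lambda$. The splitting persists by the cone criterion. If arcs or pairs of points violated thinness in arbitrarily small neighborhoods, we could iterate them to a fixed small size and take a limit in $\Lambda$.

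We now reduce the equation. It suffices to treat real $u$. Pseudodifferential operators act on half-densities on $\Sigma$ and are bounded uniformly in $t$.

\begin{lemma}\label{half}
For each metric $\tg$ near $g$, there is a real-linear, pseudodifferential isomorphism $(u,\partial_tu)\mapsto v$ from real data to complex half-densities, such that $\|v\|_{H^{s+1/2}}^2\simeq E_s[u]$ and
\begin{equation}\label{eHalf}
\partial_tv+iAv=P_{-1}v+P_{-\infty}v+f,\qquad f=P_{-1/2}\Box_{\tg}u .
\end{equation}
Here $A=(1-\Delta_\gamma)^{1/2}+i\mathcal L_\beta$ is self-adjoint with principal symbol $a$, the operators $P_{-1}$ and $P_{-1/2}$ are pseudodifferential of the indicated orders, and $P_{-\infty}$ is real-linear and smoothing. If $\tg$ is time-periodic, so are all these operators.
\end{lemma}
\begin{proof}
Let $D=\partial_t-\mathcal L_\beta$ and $B=(1-\Delta_\gamma)^{1/2}$. For the half-density $\phi=N^{(n-1)/2}u\,|d\mathrm{vol}_\gamma|^{1/2}$, the expression $\Box_{\tg}u$ is a nonvanishing multiple of $(D^2+B^2+V)\phi$, with $V$ a real function. Solve
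\[
Q^2-i[D,Q]=B^2+V
\]
modulo smoothing operators, order by order. This gives $Q=B+\frac i2B^{-1}[D,B]$ modulo order $-1$, and $(D+iQ)(D-iQ)=D^2+B^2+V$ modulo smoothing operators. Set $v=B^{-1/2}(D-iQ)\phi$. The commutator $[D,B^{-1/2}]$ cancels the zeroth order part of $iQ$, which gives \eqref{eHalf} with a smoothing operator acting on $\phi$.

Finally, $\operatorname{Im}B^{1/2}v=-\frac12(Q+\overline Q)\phi$. After cutting off $Q-B$ at low frequencies, $Q+\overline Q$ is invertible. Thus $v$ determines $\phi$, and then $D\phi$, with the stated bounds.
\end{proof}

\section{Methods for exponential growth}\label{sGrowth}

In this section, we prove theorem \ref{unstable}. We first create an attracting ray and then send a wave along it.

We use the following result of Bochi and Viana \cite[Theorem 5 and its corollary]{BV}. Let a homeomorphism of a compact metric space $\mathcal X$ preserve an ergodic probability measure of full support. For a dense set of continuous maps $\mathcal X\to\mathrm{Sp}(2m,\R)$, the associated cocycle either has all Lyapunov exponents zero almost everywhere, or has a dominated splitting over $\mathcal X$.

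\begin{lemma}\label{sink}
Suppose $\Lambda\subset K$ is chain transitive and not partially hyperbolic. Every neighborhood of $g$ contains a time-periodic metric, equal to $g$ outside $\Omega$, whose period map on $S^*\Sigma$ has a hyperbolic attracting fixed point. The orbit of this point lies over $\Omega$, and the period map multiplies the corresponding covector by a factor greater than one.
\end{lemma}
\begin{proof}
Let $\eta>0$ be small. The constants below do not depend on $\eta$.

\step{1}{A space of pseudo-orbits.}
Choose a finite, $\eta$-dense set $\{\rho_i\}\subset\Lambda$. At each $\rho_i$, center Darboux coordinates $(y,z)\in\R^{2n-2}\times\R$, with uniform size and bounds, in which $\alpha=dz+\frac12\omega(y,dy)$. Draw an edge $i\to i'$ when $\dist(\kappa\rho_i,\rho_{i'})\le C_0\eta$. For large $C_0$, every $\eta$-chain in $\Lambda$ is followed by a path, so the graph is strongly connected.

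Along an edge, $\kappa$ induces a symplectic map of the $y$ variables. Let $G_{ii'}$ be its derivative at $0$. A true orbit in $\Lambda$ follows a path $(i_j)$, and along it $d\kappa|_{\ker\alpha}$ is represented by matrices
\begin{equation}\label{true}
e^{H_j^*}G_{i_ji_{j+1}},\qquad H_j^*\in\mathfrak{sp}(2n-2),\quad |H_j^*|\le C_1\eta .
\end{equation}
Let $\mathcal X$ be the space of two-sided sequences $x=(i_j,H_j)$, where $(i_j)$ is a path and $|H_j|\le2C_1\eta$. Let $\tau$ be the shift. The product of a Markov measure and a Bernoulli measure, both of full support, is ergodic on $\mathcal X$.

\step{2}{A cycle with little growth.}
Apply the Bochi--Viana theorem near the cocycle $e^{H_0}G_{i_0i_1}$. It gives a continuous $h$, with $|h|\le C_1\eta$, such that
\[
G(x)=e^{H_0+h(x)}G_{i_0i_1}
\]
is dominated or has zero exponents.

Suppose it is dominated. Fix a true orbit and its path. The map $(H_j)\mapsto(H_j^*-h(\tau^jx))$ sends a compact, convex product of balls continuously into itself. By the Schauder--Tychonoff theorem, it has a fixed point. Thus the sequence \eqref{true} occurs as $G(\tau^jx)$ for some $x$. The uniform singular value gap for $G$ therefore holds along all orbits in $\Lambda$, contrary to the hypothesis.

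Hence the exponents vanish. By recurrence, there are $x$ and $p\ge1$ with
\[
i_p=i_0,\qquad \|G(\tau^{p-1}x)\cdots G(x)\|\le e^{\eta p}.
\]

\step{3}{A contact flow with a sink.}
For $0\le j<p$, follow $\kappa$ by three maps in the chart at $\rho_{i_{j+1}}$. The first is the Heisenberg translation taking $\kappa\rho_{i_j}$ to $0$. It preserves $\alpha$ and translates $y$. The second is $(y,z)\mapsto(e^{H_j+h(\tau^jx)}y,z)$. The third is
\[
(y,z)\mapsto(e^{-2\eta}y,e^{-4\eta}z).
\]
Near $\kappa\rho_{i_j}$, the composition is the end point of a contact isotopy $\Psi_s$, $0\le s\le1$, which is supported in the chart, is constant for $s$ near $0$ and $1$, and has a generator which is $O(\eta)$ in every $C^k$.

On the time interval $[j,j+1]$, use the isotopy $\varphi_{s-1}\Psi_s\varphi_1$, and repeat with period $p$. Its homogeneous lift is generated by $a+a_1(t)$, where $a_1$ is smooth, periodic, homogeneous of degree one, and $O(\eta)$ in every $C^k$. The period map fixes $\rho_{i_0}$. Its derivative there has norm at most $e^{-\eta p}$ on $\ker\alpha$ and equals $e^{-4\eta p}$ on the quotient. Since the lift preserves $\xi\cdot dx=|a|\alpha$, it multiplies the covector by $e^{4\eta p}$. The periodic orbit is within $O(\eta)$ of $K$, so it lies over $\Omega$.

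\step{4}{Realization by a metric.}
It suffices to match the $2$-jet of $a+a_1(t)$ along this orbit. A variation of $\gamma^{-1}$ and $\beta$ changes $a$, on the unit sphere $|\xi|_\gamma=1$, by
\[
\tfrac12\,\delta\gamma^{-1}(\xi,\xi)-\delta\beta\cdot\xi .
\]
These are all polynomials of degree at most two on the sphere, with arbitrary coefficients depending on $x$. They realize every $2$-jet at a point of $S^*\Sigma$.

By compactness, there is a finite dimensional space of variations, supported in $\Omega$, on which the map to $2$-jets is a submersion at every point near $K$. A smooth local right inverse gives time-periodic coefficients which differ from those of $g$ by $O(\eta)$ in every $C^k$. Their Hamiltonian has the same periodic orbit and the same linearization along it.
\end{proof}

\begin{proof}[Proof of theorem \ref{unstable}]
Take $\tg$ from lemma \ref{sink}. Replacing the period $p$ by a multiple, there is a small closed ball $V$ about the fixed point such that the period map $\Phi$ sends $V$ into its interior and $|\Phi\zeta|\ge8|\zeta|$ over $V$. Orbits from $V$ remain over a compact subset of $\Omega$.

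Choose $\chi\in C_c^\infty(\operatorname{int}V)$ equal to one near $\Phi(V)$, and choose a smooth $\psi$ equal to zero on $[0,1]$ and one on $[2,\infty)$. For large $\lambda$, let $\lambda_j=2^j\lambda$, and let $\Theta_j$ quantize $\chi\,\psi(|\zeta|/\lambda_j)$. Let $W(t,s)$ be the propagator of $\partial_t+iA-P_{-1}$, and $W=W(p,0)$. Propagation of singularities over one period gives
\[
(1-\Theta_{j+1})W\Theta_j=O(\lambda_j^{-\infty}):L^2\to H^k\qquad\text{for every }k .
\]
Since $A$ is self-adjoint, we also have $\|W(t,0)\Theta_jy\|=\|\Theta_jy\|+O(\lambda_j^{-1})\|y\|$ for $0\le t\le p$.

Let $y_0$ be a unit wave packet of frequency $3\lambda$ at the fixed point, and set $y_{j+1}=W\Theta_jy_j$. Then $\|y_j\|=1+O(\lambda^{-1})$ uniformly in $j$. The function equal to $W(t,jp)\Theta_jy_j$ on $[jp,(j+1)p)$ solves \eqref{eHalf} with $f=0$, up to errors and jumps which are $O(\lambda^{-\infty})$ in every $H^k$. This includes the term $P_{-\infty}v$, since the function has high frequency.

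The exact solution with data $y_0$ differs from it by $O(\lambda^{-\infty})e^{C_kt}$ in $H^k$. Hence, for any fixed $M$ and $0\le t\le M\log\lambda$, the corresponding solution $u$ of $\Box_{\tg}u=0$ satisfies
\begin{equation}\label{growth}
E_0[u](t)\gtrsim\lambda2^{t/p},\qquad E_{-1}[u](t)\lesssim1,\qquad E_s[u](0)\lesssim\lambda^{1+2s}.
\end{equation}
It is $O(\lambda^{-\infty})$, with its derivatives, outside a fixed compact subset of $\Omega$. Cutting off in space, and taking $M$ large depending on $s$, contradicts \eqref{LE}.

Suppose that every solution with data in $C_c^\infty(\Omega)$ had $E_\Omega(t)=O(2^{t/2p})$. For data supported in a fixed compact set, the Banach--Steinhaus theorem would give $E_\Omega(t)\le C2^{t/2p}E_s[u](0)$ for some $s$. This also contradicts \eqref{growth} for large $M$.
\end{proof}

\section{Three estimates for wave packets}\label{sPackets}

We now turn to theorem \ref{stable}. The first lemma here recalls how wave packets move in bounded time. The second commutes the evolution with a slowly varying weight. The third is an uncertainty principle.

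Take a finite atlas with cutoffs $\sum\psi_i^2=1$. Take dyadic cutoffs $\chi_k$, $k\ge1$, supported in $2^{k-1}\le|\xi|\le2^{k+1}$, with $\sum\chi_k^2\le 1$ and equality for large $\xi$. Let
\[
e_{i,k,x,\xi}=\psi_i\,\chi_k(D_y)\Big[(2^k/\pi)^{n/4}e^{\sqrt{-1}\,\xi\cdot(y-x)-2^{k}|y-x|^2/2}\Big].
\]
Here $x$ ranges over a compact neighborhood of $\operatorname{supp}\psi_i$ in the chart, and $2^{k-2}\le|\xi|\le2^{k+2}$. Each sheet of indices carries the measure $(2\pi)^{-n}dx\,d\xi$. We suppress $(i,k)$ and write $\zeta=(x,\xi)\in T^*\Sigma$. Boundedly many sheets lie over each point.

Set $\T v(\zeta)=\langle v,e_\zeta\rangle$. By the inversion formula for Gaussian packets, $\|\T\|\le1$ and $1-\T^*\T$ is smoothing. Also, $\||\zeta|^\sigma\T v\|$ is equivalent to $\|v\|_{H^\sigma}$, modulo lower norms. Distance in units of the packet width is measured by
\[
\pd(\zeta,\zeta')=\max(|\zeta|,|\zeta'|)^{1/2}\Big(\dist([\zeta],[\zeta'])+\big|\log(|\zeta|/|\zeta'|)\big|\Big),
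\]
where $[\zeta]\in S^*\Sigma$ is the direction. For large $m$, the integral $\int(1+\pd(\zeta,\zeta'))^{-m}d\zeta'$ is bounded uniformly in $\zeta$.

Let $S(t,s)$ be the unitary propagator of $\partial_t+iA$ for $\tg$, and let $\kappa_{t,s}$ be its Hamiltonian flow. Let $\mathcal B:L^2(\R^n)\to L^2(\R^{2n})$ be the standard Gaussian wave packet isometry.

\begin{lemma}\label{kernel}
Fix $T$, and let $|t-s|\le T$.
\begin{enumerate}
\item For each $m$, uniformly in $s$ and in a neighborhood of $g$,
\[
|\langle S(t,s)e_\zeta,e_{\zeta'}\rangle|\le C_{m,T}\big(1+\pd(\zeta',\kappa_{t,s}\zeta)\big)^{-m}.
\]
\item Restrict $\T S(t,s)\T^*$ to one pair of sheets, and to bounded $\pd$-distance from $\zeta_0$ and $\kappa_{t,s}\zeta_0$. Use the coordinates $(2^{k/2}(x-x_0),2^{-k/2}(\xi-\xi_0))$ on each side. As $\tg\to g$ and $|\zeta_0|\to\infty$, this operator is $c\,\mathcal B\mathcal M\mathcal B^*+o(1)$ in norm, up to unimodular multipliers on both sides. Here $|c|\le1$, and $\mathcal M$ is a metaplectic operator for $d\kappa_{t,s}(\zeta_0)$ in these coordinates.
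\end{enumerate}
\end{lemma}

These are the standard bounded time estimates for Fourier integral operators on wave packets \cite{CF} and for the propagation of coherent states \cite{CoR}. Each constant involves only finitely many derivatives of the metric. In particular, if $\kappa_{t,s}U$ and $U'$ are a positive distance apart in $S^*\Sigma$, then $1_{U'}\T S(t,s)\T^*1_U$ gains any given power of the frequency.

\begin{lemma}\label{commute}
Let $R\ge1$, and let $w>0$ satisfy
\begin{equation}\label{slow}
w(\zeta')/w(\zeta)\le\big(1+\pd(\zeta,\zeta')/R\big)^{C}\qquad\text{when }\max(|\zeta|,|\zeta'|)\ge R^2 .
\end{equation}
Let $\mathbf S=\T S(s+1,s)\T^*$. On functions supported where $|\kappa_{s+1,s}\zeta|\ge R^2$,
\[
\|w\,\mathbf S\,(w\circ\kappa_{s+1,s})^{-1}-\mathbf S\|\le C'/R,
\]
with $C'$ independent of $R$.
\end{lemma}
\begin{proof}
The kernel of the difference is the kernel of $\mathbf S$ times a factor which is $O(R^{-1}(1+\pd)^{C+1})$. Apply lemma \ref{kernel} and Schur's test.
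\end{proof}

A set $X\subset\R$ is \emph{$\nu$-porous at scale $l$} if every interval of length $l$ contains an interval of length $\nu l$ disjoint from $X$. We use the fractal uncertainty principle of \cite{BD}, in the form for unbounded sets given in \cite[\S2.4]{DJN}. If $X,Y\subset\R$ are $\nu$-porous at all scales between $h$ and $1$, then
\begin{equation}\label{fup}
\|1_X(x)1_Y(hD_x)\|\le C_\nu h^{c_\nu},\qquad c_\nu>0 .
\end{equation}

\begin{lemma}\label{linear}
Let $q,p:\R^{2n}\to\R^d$ be linear maps of norm at most $C_0$, each with Poisson commuting components. Let $\mathcal M$ be a metaplectic operator for $\Phi$, and suppose the matrix $\Gamma=\{q\circ\Phi,p\}$ is invertible. Suppose that either $d=1$ and $X,Y$ are $\nu$-porous at all scales above $C_0R$, or $X,Y\subset\R^d$ have diameter at most $C_0R$. Then
\[
\|1_{\{q\in X\}}\mathcal B\mathcal M\mathcal B^*1_{\{p\in Y\}}\|\le Ce^{-cR^2}+C\big(R^2\|\Gamma^{-1}\|\big)^c,
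\]
where $C$ and $c>0$ depend only on $n$, $\nu$, and $C_0$.
\end{lemma}
\begin{proof}
Let $\hat q,\hat p$ be the Weyl quantizations. The operator $\mathcal B^*1_{\{q\in X\}}\mathcal B$ is a function of $\hat q$, namely the convolution of $1_X$ with a Gaussian of bounded covariance. Let $X',Y'$ be the $R$-neighborhoods of $X,Y$. Up to an error $Ce^{-cR^2}$, the norm is therefore at most $\|1_{X'}(\hat q)\mathcal M1_{Y'}(\hat p)\|$.

A metaplectic change of variables turns this into $\|1_{X'}(x)1_{Y'}(\pm\Gamma^tD_x)\|$ on $L^2(\R^d)$. In the first case, $X'$ and $Y'$ are $\nu/2$-porous at scales above $CR$. Rescale and apply \eqref{fup} with $h=(CR)^2/|\Gamma|$; there is nothing to prove if $h\geq1$. In the second case, the Hilbert--Schmidt norm is at most $CR^d|\det\Gamma|^{-1/2}$.
\end{proof}

\section{Heisenberg relation}\label{sHeis}

We now construct the propagation observable and compute its change in one unit of time. In this section and the next, $\mathcal U\subset S^*\Sigma$ is a compact set on which $|\zeta|=|a|$, and whose maximal $\kappa$-invariant subset $\Lambda$ is thin and partially hyperbolic. We fix a compact set
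\[
U\subset\operatorname{int}\mathcal U\cap\kappa^{-1}(\operatorname{int}\mathcal U),
\]
and numbers $\sigma\in\R$ and $\eps\in(0,1)$. We write $\kappa_j=\kappa_{j+1,j}$ and $\mathbf S_j=\T S(j+1,j)\T^*$.

In an adapted norm \cite{Go}, there is a $\mu>1$ such that, on $\Lambda$,
\begin{equation}\label{adapted}
|d\kappa\,e|\ge\mu\max(1,|d\kappa\,e'|)\qquad\text{for unit vectors }e\in E^u,\ e'\in E^c\oplus E^s .
\end{equation}
The analogous statement holds for $\kappa^{-1}$. Set $b=\mu^{1/3}$.

\begin{definition}
The forward cost of staying in $\mathcal U$ is
\[
d_j^+(\rho)=\inf_{\rho_0,\rho_1,\ldots\in\mathcal U}\Big(\dist(\rho,\rho_0)+\sum_{k\ge1}b^{-k}\dist(\kappa_{j+k-1}\rho_{k-1},\rho_k)\Big).
\]
The backward cost $d_j^-$ is defined in the same way, with $\kappa_{j-k}^{-1}$ in place of $\kappa_{j+k-1}$. For a large parameter $R$, the observable is multiplication by
\[
w_j=\langle\zeta\rangle^\sigma\Big(\frac{r+d_j^-}{r+d_j^+}\Big)^\eps,\qquad \langle\zeta\rangle=\max(|\zeta|,R^2),\qquad r=R\langle\zeta\rangle^{-1/2}.
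\]
\end{definition}

The costs are bounded and $1$-Lipschitz. Thus, with constants depending on $R$,
\begin{equation}\label{order}
|\zeta|^{\sigma-\eps/2}\lesssim w_j\lesssim|\zeta|^{\sigma+\eps/2}.
\end{equation}
If $\max(|\zeta|,|\zeta'|)\ge R^2$, then $\langle\zeta'\rangle/\langle\zeta\rangle\le(1+\pd/R)^2$ and $|d_j^\pm(\zeta)-d_j^\pm(\zeta')|\le r(\zeta)\pd/R$. Hence $w_j$ satisfies \eqref{slow} with a constant independent of $R$.

For a frequency threshold $\lambda_0\ge2R^2$, let $\chi_U$ be the characteristic function of $\{[\zeta]\in U,\ |\zeta|\ge\lambda_0\}$. Define the weighted evolution and the nearly trapped set by
\[
L_j=\chi_Uw_{j+1}\mathbf S_jw_j^{-1}\chi_U,\qquad Z_j=\{\chi_U=1,\ d_j^+\le r,\ d_j^-\le r\}.
\]

\begin{lemma}\label{heis}
For $\tg$ in a small neighborhood of $g$, of radius $\delta$,
\[
L_j=\chi_U\mathbf S_jm_j+O(R^{-1}+\delta),
\]
where $0\le m_j\le\chi_U$, and $m_j\le1-c$ outside $Z_j$. The constants do not depend on $j$, $R$, or $\lambda_0$.
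\end{lemma}
\begin{proof}
If $\rho\in U$, then both $\rho$ and $\kappa_j\rho$ lie in $\mathcal U$. Adding one point to the start of a sequence gives
\[
d_{j+1}^+(\kappa_j\rho)\ge b\,d_j^+(\rho),\qquad d_{j+1}^-(\kappa_j\rho)\le b^{-1}d_j^-(\rho).
\]
Since $\kappa$ conserves $a$, we have $|\kappa_j\zeta|=(1+O(\delta))|\zeta|$ over $U$. Therefore, for a suitable $C$,
\[
m_j:=\frac{\chi_U}{1+C\delta}\,\frac{w_{j+1}\circ\kappa_j}{w_j}\le\chi_U\Big(\frac{r+d_j^-/b}{r+d_j^-}\cdot\frac{r+d_j^+}{r+bd_j^+}\Big)^\eps .
\]
The right side is at most one, and at most $1-c$ if either cost exceeds $r$. Now apply lemma \ref{commute}.
\end{proof}

\section{Phase space refinements}\label{sRefine}

The observable gives no decay on $Z_j$. We now show that a wave cannot be concentrated on these sets at two times which are $C\log R$ apart. This uses the following description of their fine structure, which is proven in the appendix. The projections of the splitting onto $E^u$ and $E^s$ are denoted by $\pi^u$ and $\pi^s$.

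\begin{lemma}\label{geom}
There are constants $\nu,C_0>0$ with the following property. Let $\tg_l\to g$ and $r_l\to0$, and let $j_l$ be any integers. Let $Y_l=\{d_{j_l}^+\le r_l,\ d_{j_l}^-\le r_l\}\subset S^*\Sigma$, with the costs defined by $\tg_l$. Suppose $\rho_l\in Y_l$ and $\rho_l\to\rho$. Then $\rho\in\Lambda$.

Let $Y_\infty\subset T_\rho S^*\Sigma$ be the set of limits of $(\rho_l'-\rho_l)/r_l$ with $\rho_l'\in Y_l$. In case (a), the sets $\pi^uY_\infty$ and $\pi^sY_\infty$ are $\nu$-porous at all scales above $C_0$. In case (b), they have diameter at most $C_0$.
\end{lemma}

\begin{lemma}\label{uncertain}
There is a $C_1$ such that the following holds for all large $R$, with $T=\lceil C_1\log R\rceil$. If $\lambda_0$ is large and $\tg$ is in a small neighborhood of $g$, both depending on $R$, then for all $j$,
\[
\|1_{Z_{j+T}}\T S(j+T,j)\T^*1_{Z_j}\|\le\tfrac12 .
\]
\end{lemma}
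\begin{proof}
Fix $R$ and $T$. It suffices to show that the upper limit of the norm is less than $1/2$ along any sequence with $\tg\to g$, $\lambda_0\to\infty$, and $j$ arbitrary. We pass to subsequences freely.

\step{1}{Localization.}
Fix a large $M$. Partition $Z_j$ into cells contained in $\pd$-balls of radius $M$, such that the concentric balls of radius $3M$ have bounded overlap. At high frequency, $\pd$ is asymptotically given by a norm on these balls, so the overlap bound is independent of $M$ and $T$.

Pair each cell with the image under $\kappa_{j+T,j}$ of its larger ball. By lemma \ref{kernel} and Schur's test, the part of the operator outside these blocks has norm at most $C_T/M$. The sum of the blocks has norm at most $C$ times the supremum of the norms of the blocks on single pairs of sheets. This $C$ is independent of $M$, $R$, and $T$.

\step{2}{The limit of a block.}
Take a sequence of nonzero blocks, and a point $\zeta_l\in Z_j$ in each. Their directions converge to some $\rho\in\Lambda$, which we normalize by $|a(\rho)|=1$. On both sides of the block, $r=(1+o(1))R|\zeta_l|^{-1/2}$.

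The coordinates of lemma \ref{kernel} identify the two sides with subsets of the tangent spaces of $T^*\Sigma$ at $\rho$ and $\kappa^T\rho$. These identifications are symplectic and bounded independently of $T$. We may assume that the closures of the rescaled sets converge in the Hausdorff sense. Apply lemma \ref{geom} at both times, with $r_l=2R|\zeta_l|^{-1/2}$. For large $l$, the initial set lies in $\{\pi^sz\in Y\}$ and the final set lies in $\{\pi^uz\in X\}$. Here $X$ and $Y$ are unit neighborhoods of translates of $2R$ times the sets in that lemma. They satisfy the hypothesis of lemma \ref{linear} with fixed constants.

\step{3}{Uncertainty.}
Identify $\ker\alpha$ with $\ker da\cap\ker(\xi\cdot dx)$. The components of $\pi^u$ have the form $\omega(\cdot,e)$ with $e\in E^s$, and those of $\pi^s$ have this form with $e\in E^u$. Thus each family Poisson commutes. Up to uniformly bounded and invertible factors, $\Gamma=\{\pi^u\circ d\kappa^T,\pi^s\}$ is the matrix of $d\kappa^T|_{E^u}$. Hence $\|\Gamma^{-1}\|\le C\mu^{-T}$.

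By lemmas \ref{kernel} and \ref{linear}, the upper limit of the full norm is at most
\[
Ce^{-cR^2}+C(R^2\mu^{-T})^c+C_T/M .
\]
Take $C_1=3/\log\mu$, then $R$ large, and then $M$ large.
\end{proof}

The gain from this lemma is small, but it is larger than the error in the Heisenberg relation.

\begin{proposition}\label{contract}
There are $R$, $T$, $\lambda_0$, $\theta>0$, and a neighborhood of $g$, in which $\|L_{j+T}\cdots L_j\|\le1-\theta$ for all $j$.
\end{proposition}
\begin{proof}
Take $T$ from lemma \ref{uncertain}. Let $\|F_0\|=1$, let $F_{i+1}=\mathbf S_{j+i}m_{j+i}F_i$, and write $\|F_{T+1}\|^2=1-\vartheta$. Each $\mathbf S_j$ is a contraction, and $(1-m)^2\le1-m^2$ for $0\le m\le1$. Thus, for $0\le i\le T$,
\[
\|(1-m_{j+i})F_i\|\le\sqrt\vartheta,\qquad \|(1-1_{Z_{j+i}})F_i\|\le c^{-1}\sqrt\vartheta .
\]
It follows that
\[
F_T=1_{Z_{j+T}}\mathbf S_{j+T-1}\cdots\mathbf S_j1_{Z_j}F_0+O(T\sqrt\vartheta).
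\]
Since $1-\T^*\T$ is smoothing, the product can be replaced by $\T S(j+T,j)\T^*$, with an error which tends to zero as $\lambda_0\to\infty$. Lemma \ref{uncertain} then gives $\sqrt{1-\vartheta}\le\frac34+CT\sqrt\vartheta$, so that $\vartheta\ge c/T^2$.

By lemma \ref{heis}, if $\delta\le R^{-1}$, then
\[
\|L_{j+T}\cdots L_j\|\le1-\frac{c}{2T^2}+\frac{CT}{R}.
\]
Since $T=O(\log R)$, the right side is less than one for large $R$.
\end{proof}

\section{Local decay}\label{sDecay}

We now sum over time, and then pass from a neighborhood of one invariant set to the whole phase space.

Let $u$ be as in \eqref{LE}, let $v$ be given by lemma \ref{half}, and set $F_j=\T v(j)$. Define
\[
\tn{F}_\sigma^2=\sum_{0\le j\le t_1}\big\||\zeta|^\sigma F_j\big\|^2,\qquad
\mathcal N_\sigma^2=\|v(0)\|_{H^\sigma}^2+\int_0^{t_1}\big(\|f\|_{H^\sigma}^2+\|v\|_{H^{\sigma-1}}^2\big)dt .
\]
Duhamel's formula and the energy estimate on unit intervals give, for $j+1\le t_1$,
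\begin{equation}\label{duhamel}
F_{j+1}=\mathbf S_jF_j+G_j,\qquad \tn{G}_\sigma+\tn{F}_{\sigma-1}\lesssim\mathcal N_\sigma .
\end{equation}
Constants in this section may depend on $\tg$, but not on $u$ or $t_1$.

\begin{lemma}\label{entrance}
Let $U$ be as in section \ref{sHeis}, and let $V$ be an open neighborhood of the entrance set $\kappa^{-1}U\setminus\operatorname{int}U$. For all $\sigma$ and $\eps>0$, in some neighborhood of $g$,
\[
\tn{1_UF}_\sigma\lesssim\mathcal N_{\sigma+\eps}+\tn{1_VF}_{\sigma+\eps}.
\]
\end{lemma}
\begin{proof}
Use the observable of order $\sigma+\eps/2$. The sequence $y_j=w_j\chi_UF_j$ satisfies
\[
y_{j+1}=L_jy_j+w_{j+1}\chi_U\big(\mathbf S_j(1-\chi_U)F_j+G_j\big).
\]
By proposition \ref{contract}, products of the $L_j$ decay exponentially. By Young's inequality, the $\ell^2$ norm of $y$ is bounded by $\|y_0\|$ and the $\ell^2$ norm of the source.

The complement of $\operatorname{int}U\cup V$ is compact, and its image under $\kappa_j$ is a positive distance from $U$. Its contribution, and that of frequencies below $\lambda_0$, is bounded by $\tn{F}_{\sigma-1}$. The result follows from \eqref{order} and \eqref{duhamel}.
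\end{proof}

\begin{proof}[Proof of theorem \ref{stable}]
Call $\rho\in S^*\Sigma$ \emph{good} if it has a neighborhood $V$ with the following property: for all $\sigma$ and $\eps>0$, the estimate $\tn{1_VF}_\sigma\lesssim\mathcal N_{\sigma+\eps}$ holds in some neighborhood of $g$. The remaining points form a compact set $\mathcal K$. We show that it is empty.

\step{1}{Propagation.}
Suppose $\varphi_{-s}\rho$ lies outside $\overline\Omega$ for some $s\in[0,1]$. By pseudolocality, $v(j-s)$ is controlled near that point by its lower norms. Duhamel's formula and lemma \ref{kernel} show that $\rho$ is good. Similarly, \eqref{duhamel} shows that $\rho$ is good if $\kappa^{-1}\rho$ is. Thus $\kappa^{-1}\mathcal K\subset\mathcal K$, and backward orbits from $\mathcal K$ lie over $\overline\Omega$.

\step{2}{A chain transitive set which nothing in $\mathcal K$ enters.}
Suppose $\mathcal K\ne\emptyset$. We use a construction of Conley \cite{Co} for the map $\kappa^{-1}$ on $\mathcal K$. For $\rho\in\mathcal K$, let $O_\eta(\rho)$ be the set of end points of nontrivial $\eta$-chains starting at $\rho$. It is relatively open, and $\kappa^{-1}\overline{O_\eta(\rho)}\subset O_\eta(\rho)$. The set
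\[
C(\rho)=\bigcap_\eta O_\eta(\rho)=\bigcap_\eta\overline{O_\eta(\rho)}
\]
is nonempty and compact, and $C(\rho')\subset C(\rho)$ whenever $\rho'\in C(\rho)$.

By Zorn's lemma, one of these sets, $C=C(\rho)$, is minimal. Then $C(\rho')=C$ for all $\rho'\in C$. Fine chains starting in $C$ stay close to $C$, so $C$ is invariant and chain transitive. By step 1, $C\subset K$. By hypothesis, it is thin and partially hyperbolic. Thus a small compact neighborhood $\mathcal U$ of $C$ satisfies the assumptions of section \ref{sHeis}.

Let $O=O_\eta(\rho)$, with $\eta$ so small that $\overline O\subset\operatorname{int}\mathcal U\cap\kappa^{-1}(\operatorname{int}\mathcal U)$. Let $U$ be a very small compact neighborhood of $\overline O$ in $S^*\Sigma$. A point of $\mathcal K\cap\kappa^{-1}U$ is close to the compact subset $\kappa^{-1}\overline O$ of $O$, so it lies in $O\subset\operatorname{int}U$. Hence the entrance set of $U$ consists of good points.

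By compactness and lemma \ref{entrance}, every point of $\operatorname{int}U$ is good. This contradicts $C\subset\mathcal K$.

\step{3}{Conclusion.}
Since $\mathcal K$ is empty, a finite cover gives $\tn{F}_{1/2}\lesssim\mathcal N_{1/2+\eps}$ in a neighborhood of $g$. The energy estimate on unit intervals gives
\[
\int_0^{t_1}\|v\|_{H^{1/2}}^2dt\lesssim\|v(0)\|_{H^{1/2+\eps}}^2+\int_0^{t_1}\big(\|f\|_{H^{1/2+\eps}}^2+\|v\|_{H^{-1/2+\eps}}^2\big)dt .
\]
Interpolate the last norm between $H^{-1/2}$ and $H^{1/2}$, and absorb the second of these on the left. By lemma \ref{half}, this is \eqref{LE} with $s=\eps$.
\end{proof}

\section{Angular momentum and thin trapping}\label{sAngular}

It remains to show that thinness is automatic in the cases of theorem \ref{main}. The idea is that a trapped unstable arc would create an attractor, and a volume preserving flow has no proper attractors. In axisymmetry, we apply this at fixed angular momentum.

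\begin{proposition}\label{thin}
In each of the cases (i)--(iii), if every chain transitive subset of $K$ is partially hyperbolic, then every such subset is thin.
\end{proposition}
\begin{proof}
Take a chain transitive set. Let $\Lambda\subset K$ be its saturation by the flow and, in case (i), by rotations. The splitting extends to $\Lambda$ and is invariant under these symmetries, by uniqueness. It suffices to show that $\Lambda$ is thin. We treat unstable leaves; stable leaves are treated by reversing time.

We use two observations. First, two distinct points which both lie on closed orbits cannot be asymptotic. Thus (b) holds if all orbits in $\Lambda$ are closed. Second, if $d=1$ and $\Lambda$ contains an unstable arc, then a limit of forward images of the arc contains a whole leaf. In that case,
\[
\Lambda'=\{\rho\in\Lambda:\ \text{the strong unstable leaf of $\rho$ lies in }\Lambda\}
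\]
is nonempty, compact, invariant, and a union of leaves.

\step{1}{Zero entropy.}
If $d=1$, an unstable arc in $\Lambda$ would give positive entropy, since its length grows exponentially. So (a) holds. If $d=2$, then $\Lambda$ is a chain transitive hyperbolic set for the flow. By the shadowing lemma, it is either one closed orbit or has a horseshoe in every neighborhood. By condition 2, a nearby horseshoe would lie in $K$. So (b) holds.

\step{2}{Two space dimensions.}
Here $d=1$. Suppose $\rho\in\Lambda'$. Flowing its local unstable leaf gives a surface in $\Lambda'$ transverse to $E^s$. By invariance of domain, the local stable leaves through this surface fill a neighborhood of $\rho$.

All points of this neighborhood stay near $\Lambda'$ and converge to it. The invariant measure $|\alpha\wedge d\alpha|$ is finite near $K$. By Poincar\'e recurrence, almost all of these points are recurrent, and hence lie in $\Lambda'$. Since $\Lambda'$ is closed, all of them do. Thus $\Lambda'$ is open and closed in $S^*\Sigma$, which contradicts $\overline\Omega\ne\Sigma$.

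\step{3}{Axisymmetry with $d=2$.}
Let $J=\xi(\partial_\phi)$ be the angular momentum, and let $\ell=J/a$ near $K$. This function is conserved, so it is constant on strong leaves. Let $X$ and $Y$ generate the flow and the rotations on $S^*\Sigma$, and set
\[
\mathcal Q=\{\rho\in K:d\ell=0\}=\{\rho\in K:Y\in\R X\}.
\]
To see the equality, note that $d\ell=0$ means $H_J=\ell H_a$. Conversely, if $Y=cX$, then applying $\alpha$ gives $c=\ell$. So $H_J-\ell H_a$ is radial, and it vanishes because it annihilates $a$.

Every orbit in $\mathcal Q$ is closed. If $\ell\ne0$, it is an orbit of the rotations. If $\ell=0$, it lies in their fixed set in $S^*\Sigma$, which is a compact one dimensional manifold.

The field $Y$ is invariant and bounded, so it lies in $E^c$. If $d=2$, then $E^c=\R X$. Hence $\Lambda\subset\mathcal Q$, and (b) holds.

\step{4}{Axisymmetry with $d=1$.}
Suppose $\Lambda'\neq\emptyset$, and replace it by a nonempty intersection with a level $\ell=\ell_0$. Let $\mathcal L=\{J=\ell_0a\}\subset S^*\Sigma$. At a $\gamma$-unit covector $\xi$,
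\[
J-\ell_0a=\xi(\mathbf k)-\ell_0,\qquad \mathbf k=\partial_\phi+\ell_0\beta .
\]
Over $O=\{|\mathbf k|_\gamma>|\ell_0|\}\subset\Sigma$, the set $\mathcal L$ is a regular level and a circle bundle. This bundle has full measure in the regular part of $\mathcal L$, since the remainder lies in a three dimensional submanifold.

Near $K$, the regular part of $\mathcal L$ carries the invariant measure $\delta(\ell-\ell_0)|\alpha\wedge(d\alpha)^2|$. This measure is finite. Indeed, over $O$,
\[
\int_{S^2}\delta\big(\xi(\mathbf k)-\ell_0\big)\,d\xi=2\pi/|\mathbf k|_\gamma .
\]
This is bounded if $\ell_0\ne0$. If $\ell_0=0$, it is integrable, because $\partial_\phi$ vanishes only on the axis, and only to first order.

The set $\Lambda'$ contains a leaf, so it is not contained in $\mathcal Q$. At $\rho\in\Lambda'\setminus\mathcal Q$, the tangent space of $\mathcal L$ is spanned by $X$, $Y$, $E^u$, and $E^s$. Flowing and rotating the local unstable leaf gives a hypersurface of $\mathcal L$ which lies in $\Lambda'$ and is transverse to $E^s$. The recurrence argument of step 2 shows that $\Lambda'$ contains a neighborhood of $\rho$ in $\mathcal L$.

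Therefore $\Lambda'$ contains the whole circle bundle over some component $O'$ of $O$. In particular, $O'\subset\Omega$. If $\ell_0=0$, then $O'$ is the complement of the axis, which contradicts $\overline\Omega\ne\Sigma$.

If $\ell_0\ne0$, consider the nonempty open set
\[
\mathcal W=\{\rho\text{ over }O':\ \ell_0(J-\ell_0a)>0\}.
\]
The inequality is conserved and can hold only over $O$. Thus $\mathcal W$ is invariant, and $\overline{\mathcal W}\subset K$. By condition 3, the conserved function $\ell_0(J-\ell_0a)/|a|$ is continuous on $\overline{\mathcal W}$. It is positive in $\mathcal W$ and zero on the boundary. The set $\mathcal W_0$ where it attains its maximum is therefore a compact, invariant subset of $\mathcal W\cap\mathcal Q$.

A minimal $\kappa$-invariant subset of $\mathcal W_0$ is chain transitive, so it is partially hyperbolic. The conserved function is constant on its local strong unstable leaves, so they lie in $\mathcal W_0\subset\mathcal Q$. This is impossible, since all orbits in $\mathcal Q$ are closed. Hence $\Lambda'=\emptyset$, and (a) holds.
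\end{proof}

\subsection{Summary of estimates}

We now collect the results to prove theorem \ref{main}. If every chain transitive subset of $K$ is partially hyperbolic, then proposition \ref{thin} and theorem \ref{stable} give, for each $\eps>0$ and all $\tg$ in a neighborhood of $g$,
\[
\int_0^{t_1}E_0[u]\,dt\lesssim E_\eps[u](0)+\int_0^{t_1}\big(\|\Box_{\tg}u\|_{H^\eps}^2+E_{-1}[u]\big)dt .
\]
This is (I). If one such subset is not partially hyperbolic, theorem \ref{unstable} gives (II). The two alternatives exclude each other. \qed

\appendix
\section{Estimates on nearly trapped orbits}

We prove lemma \ref{geom}. The method is to magnify a configuration of nearly trapped points by the flow, until it becomes a configuration in $\Lambda$ of fixed size. We treat $\pi^u$; the argument for $\pi^s$ uses the inverse maps. Differences of nearby points are taken in exponential charts, and we pass to subsequences freely.

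\begin{proof}[Proof of lemma \ref{geom}]
By the definition of the costs, each $\rho_l'\in Y_l$ is within $2r_l$ of the point $\rho'_{l,0}$ of a two-sided sequence $(\rho_{l,k}')$ in $\mathcal U$. This sequence follows the maps $\kappa_{j_l+k}$ with errors $O(r_lb^{|k|})$. If $k_l\ge0$ and $r_lb^{k_l}\to0$, every limit point of $\rho'_{l,k_l}$ has its whole $\kappa$-orbit in $\mathcal U$, and so lies in $\Lambda$. In particular, $\rho\in\Lambda$.

\step{1}{Linear separation.}
Take $z',z''\in Y_\infty$, and let $\Delta_{l,k}$ be the difference of the corresponding sequences. For fixed $k$, the limit $\Delta_k=\lim_l\Delta_{l,k}/r_l$ satisfies
\[
\Delta_0=z''-z'+O(1),\qquad \Delta_{k+1}=d\kappa\,\Delta_k+O(b^k).
\]
Since $b<\mu$, inequality \eqref{adapted} gives
\begin{equation}\label{sep}
\pi^u\Delta_k=d\kappa^k\big(\pi^u(z''-z')+e_k\big),\qquad |e_k|\le C_2,
\end{equation}
with $C_2$ independent of all choices. Suppose $|\pi^u(z''-z')|\ge2C_2$. Then \eqref{adapted} also shows that $b^k$ and the component of $\Delta_k$ in $E^c\oplus E^s$ are both $o(|\pi^u\Delta_k|)$ as $k\to\infty$.

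\step{2}{Separation to a fixed distance.}
Fix a narrow cone field about $E^u$, defined near $\Lambda$, and a small $\eta_0>0$. By step 1, we can fix $k_1$ such that $\Delta_{k_1}$ is well inside the cone and $b^{k_1}/|\Delta_{k_1}|$ is small. We have
\[
\Delta_{l,k+1}=d\kappa_{j_l+k}(\rho'_{l,k})\,\Delta_{l,k}+O\big(|\Delta_{l,k}|^2+r_lb^k\big).
\]
For large $l$, induction from $k=k_1$ shows that $\Delta_{l,k}$ stays in the cone and grows by a factor at least $\mu^{1/2}$ at each step, until the first time $k_l$ when its length exceeds $\eta_0$. The induction closes because $b<\mu^{1/2}$. Indeed, $r_lb^k/|\Delta_{l,k}|$ decreases geometrically, so the errors stay small and the sequences stay near $\Lambda$. Moreover, $k_l\to\infty$ and $r_lb^{k_l}\to0$.

At time $k_l$, the two sequences converge to distinct points of $\Lambda$. Their backward orbits stay within $O(\eta_0)$ of each other, with differences in the unstable cone. This characterizes points of the same local strong unstable leaf \cite{HPS}. In case (b) that is impossible, so $\pi^uY_\infty$ has diameter at most $2C_2$.

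\step{3}{Porosity.}
Now assume (a). Let $M$ be a large integer, and let $\nu=1/(2M+1)$. Suppose an interval $I\subset E^u(\rho)$, with $|I|\ge2C_2/\nu$, has no subinterval of length $\nu|I|$ disjoint from $\pi^uY_\infty$. Divide $I$ into $2M+1$ equal parts and use every other one. This gives $z_0,\ldots,z_M\in Y_\infty$ whose projections increase by steps between $\nu|I|$ and $3\nu|I|$.

Apply steps 1 and 2 to the $M$ consecutive differences $\Delta^i_{l,k}$, with a common $k_1$. Stop when the diameter $D_{l,k}$ of the whole configuration first exceeds $\eta_0$. By \eqref{sep}, at time $k_1$ the differences lie in the same half of the cone, and the ratios of their lengths are bounded by an absolute constant.

We claim that these ratios stay bounded, independently of $M$. At each step, all the differences are acted on by the same linear map, with relative errors at most
\[
\eta_k=C\Big(D_{l,k}+\frac{r_lb^k}{\min_i|\Delta^i_{l,k}|}\Big).
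\]
The first term grows geometrically up to $O(\eta_0)$, and the second decreases geometrically from a small value. Thus $\sum\eta_k\le C$.

Since $d=1$, domination makes the linear map a contraction on directions in the cone. The largest difference $s_k$ between the slopes of the $\Delta^i_{l,k}$ therefore satisfies $s_{k+1}\le\mu^{-1/2}s_k+C\eta_k$. Hence $\sum s_k\le C$. At each step, the ratio of two lengths changes by a factor $1+O(s_k+\eta_k)$. This proves the claim.

In the limit, we obtain $M+1$ points of $\Lambda$ on one local strong unstable leaf. Their diameter is comparable to $\eta_0$, and consecutive points are at most $C\eta_0/M$ apart. If this could happen for arbitrarily large $M$, a Hausdorff limit would be an arc of a strong unstable leaf contained in $\Lambda$. That contradicts (a). Hence there is an $M$ for which it never happens, and the lemma holds with this $\nu$ and $C_0=2C_2/\nu$.
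\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BS} P. Blue and A. Soffer, Improved decay rates with small regularity loss for the wave equation about a Schwarzschild black hole, arXiv preprint (2006).
\bibitem{Bo} J. Bochi, $C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero center Lyapunov exponents, arXiv:0801.2960.
\bibitem{BG} J. Bochi and N. Gourmelon, Some characterizations of domination, Math. Z. 263 (2009).
\bibitem{BV} J. Bochi and M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, Ann. of Math. 161 (2005).
\bibitem{BD} J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, Ann. of Math. 187 (2018).
\bibitem{CW} H. Christianson and J. Wunsch, Local smoothing for the Schr\"odinger equation with a prescribed loss, Amer. J. Math. 135 (2013).
\bibitem{CR} F. Colombini and J. Rauch, Smooth localized parametric resonance for wave equations, J. Reine Angew. Math. 616 (2008).
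\bibitem{CoR} M. Combescure and D. Robert, Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow, Asymptot. Anal. 14 (1997).
\bibitem{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS 38, AMS (1978).
\bibitem{CF} A. C\'ordoba and C. Fefferman, Wave packets and Fourier integral operators, Comm. Partial Differential Equations 3 (1978).
\bibitem{Cu} P. Cunha et al., Chaotic lensing around boson stars and Kerr black holes with scalar hair, arXiv:1609.01340.
\bibitem{DRS} M. Dafermos, I. Rodnianski, and Y. Shlapentokh-Rothman, Decay for solutions of the wave equation on Kerr exterior spacetimes III, Ann. of Math. 183 (2016).
\bibitem{DS} S. Dolan and J. Shipley, Stable photon orbits in stationary axisymmetric electrovacuum spacetimes, arXiv:1605.07193.
\bibitem{Dy} S. Dyatlov, Asymptotics of linear waves and resonances with applications to black holes, Comm. Math. Phys. 335 (2015).
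\bibitem{DJN} S. Dyatlov, L. Jin, and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, J. Amer. Math. Soc. 35 (2022).
\bibitem{FT} F. Faure and M. Tsujii, Fractal Weyl law for the Ruelle spectrum of Anosov flows, Ann. H. Lebesgue 6 (2023).
\bibitem{Go} N. Gourmelon, Adapted metrics for dominated splittings, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem{Hi} P. Hintz, Normally hyperbolic trapping on asymptotically stationary spacetimes, arXiv:1811.07843.
\bibitem{HPS} M. Hirsch, C. Pugh, and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer (1977).
\bibitem{Ke} J. Keir, Slowly decaying waves on spherically symmetric spacetimes and ultracompact neutron stars, Class. Quantum Grav. 33 (2016).
\bibitem{MS} S. Ma and J. Szeftel, Energy-Morawetz estimates for the wave equation in perturbations of Kerr, arXiv:2410.02341.
\bibitem{Ma} R. Ma\~n\'e, A proof of the $C^1$ stability conjecture, Publ. Math. IH\'ES 66 (1987).
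\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru, and M. Tohaneanu, Strichartz estimates on Schwarzschild black hole backgrounds, Comm. Math. Phys. 293 (2010).
\bibitem{NZ1} S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, Acta Math. 203 (2009).
\bibitem{NZ2} S. Nonnenmacher and M. Zworski, Decay of correlations for normally hyperbolic trapping, Invent. Math. 200 (2015).
\bibitem{PR} G. Popov and T. Rangelov, Exponential growth of the local energy for moving obstacles, Osaka J. Math. 26 (1989).
\bibitem{Ral} J. Ralston, Solutions of the wave equation with localized energy, Comm. Pure Appl. Math. 22 (1969).
\bibitem{Sb} J. Sbierski, Characterisation of the energy of Gaussian beams on Lorentzian manifolds, Anal. PDE 8 (2015).
\bibitem{Sj} J. Sj\"ostrand, Geometric bounds on the density of resonances for semiclassical problems, Duke Math. J. 60 (1990).
\bibitem{Va} L. Vacossin, Spectral gap for obstacle scattering in dimension 2, Anal. PDE 17 (2024).
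\bibitem{WZ} J. Wunsch and M. Zworski, Resolvent estimates for normally hyperbolic trapped sets, Ann. Henri Poincar\'e 12 (2011).
\end{thebibliography}

\end{document}
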